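\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eexample}{\hfill $\triangle$}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title{Pseudo-codewords are unavoidable in good codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
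The pseudo-codewords of a code depend on how the code is represented, so
one may hope to remove them by choosing a better representation. We show
that for every asymptotically good binary linear code this requires
exponential size. Any convex set which contains such a code and lies in
the fundamental cone of the matrix of all its parity checks needs linear
and semidefinite descriptions of size $2^{\Omega(n)}$, whatever auxiliary
variables are used. In particular, the codeword polytope of every good
code has linear and semidefinite extension complexity $2^{\Theta(n)}$. For
an arbitrary $[n,k,d]$ code, we show that linear descriptions need size
$n^{-O(1)}\exp(\Omega((kd/(n\log n))^{1/3}))$. Thus polynomial size forces
$kd=O(n\log^4n)$, which is sharp up to the power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction and Background}\label{section:intro}

An efficient decoder works with a representation of a code, such as a
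Tanner graph or a system of linear inequalities. Most representations
admit vectors which pass all of the decoder's tests but are not mixtures
of codewords. These \emph{pseudo-codewords} separate linear programming
decoding \cite{FWK} from maximum-likelihood decoding, and they also
obstruct message passing. Koetter, Li, Vontobel and Walker \cite{KLVW}
showed that the pseudo-codewords arising from finite covers of the Tanner
graph of a parity-check matrix $H$ are the integer points of the
\emph{fundamental cone} $\cK(H)$ which reduce modulo $2$ to codewords.
They stressed that this cone belongs to the matrix and not to the code,
and they proposed to judge codes through their efficient representations.

This point of view raises a basic question. \emph{Can a good code have a
small representation without harmful pseudo-codewords?} Here a family of
codes is \emph{good} if its dimension $k$ and minimum distance $d$ both
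grow linearly with the length $n$. There is much freedom to exploit. We
may design the code, add redundant checks, introduce state variables, or
pass from linear to semidefinite constraints.

Negative answers are known for particular kinds of representation. Good
codes have no cycle-free Tanner graphs \cite{ETV}, and their trellises
have exponentially many states \cite{LV}. Kashyap \cite{Kashyap} proved
that the fundamental polytope of a good code differs from the codeword
polytope even if every dual codeword is used as a check; see also
\cite{NvZ} for minor-closed families in general. For random LDPC codes,
Ghazi and Lee \cite{GL} bounded the performance of the Sherali--Adams and
Lasserre hierarchies. These results leave open whether some other
linear program of polynomial size describes some good code exactly.

Lower bounds for unrestricted linear and semidefinite descriptions belong
to the theory of extension complexity \cite{Yannakakis,GPT}. They are
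known for cut polytopes \cite{FMPTW,LRS}, for matching polytopes
\cite{Rothvoss,OpenAI}, for certain independent set polytopes \cite{GJW},
and for constraint satisfaction problems \cite{CLRS,KMR,KL}. In each case
the polytope has a rich, known structure into which a hard problem can be
embedded. For our question the code is arbitrary, and we know only its
three parameters.

We answer the question in the negative. Let $\cK(C^\perp)$ be the
fundamental cone of the matrix of \emph{all} parity checks of a binary
linear code $C$, and let $K$ be any convex set with
$C\subseteq K\subseteq\cK(C^\perp)$. For instance, $K$ may be the codeword
polytope $\conv(C)$ or the cone $\cK(C^\perp)$ itself.

\begin{itemize}
\item If $C$ is good, then every linear or semidefinite representation of
$K$ has size $2^{\Omega(n)}$ (Theorem~\ref{theorem:good} and
Corollary~\ref{cor:good}). This is optimal up to the constant in the
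exponent.

\item The obstruction is severe. For a good code, every representation
of size at most $2^{cn}$, with $c>0$ small, admits a vector which violates
the inequality of some parity check by a factor of $2^{cn}$. For Tanner
graphs, with or without hidden bits, this vector can be taken to come from
a finite cover (Corollary~\ref{cor:covers}).

\item If $C$ is any $[n,k,d]$ code, then every linear representation of
$K$ has size at least
$$
\frac1{20n^2}\exp\left(\frac1{2500}
\Big(\frac{kd}{n\log(en)}\Big)^{1/3}\right)
$$
(Theorem~\ref{theorem:general}). This applies to every family with
constant rate and polynomially growing distance. It also shows that cycle
codes, which have representations of polynomial size and can reach
$kd=\Omega(n\log n)$, are extremal up to a power of $\log n$.
\end{itemize}

These statements are unconditional. They concern exactness on all received
words, and so they are compatible with the fact that linear programming
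decoders can approach capacity on typical noise \cite{FS}.

The proofs use the minimum distance of $C$ to make the \emph{dual}
codewords look uniform to polynomials of low degree. As in
\cite{CLRS,LRS}, we then show that a small representation is no stronger
than a low-degree certificate of nonnegativity. In the semidefinite case
we follow a weighted Gram matrix of Fourier coefficients through the
coordinates one at a time. The closest precedent is the smoothing theorem
of \cite{OpenAI}, where such a matrix is controlled in the Frobenius norm.
That theorem averages over a large gadget at each coordinate, whose
parameter is chosen after the matrix function has been fixed. A general
code offers no such gadget. We work instead with a Schatten norm of
exponent close to $1$, and we need inequalities with nearly sharp
constants.

The paper is arranged as follows. Section~\ref{section:rep} defines
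representations and gives examples. Section~\ref{section:thinning} proves
the analytic result on which the semidefinite bound rests.
Section~\ref{section:cone} connects it with the fundamental cone. Good
codes are treated in Section~\ref{section:good} and arbitrary codes in
Section~\ref{section:general}.

\section{Representations and Pseudo-Codewords}\label{section:rep}

Throughout, $C\subseteq\F_2^n$ is a linear code of dimension $k\ge1$ and
minimum distance $d$. We also regard it as a subset of
$\{0,1\}^n\subset\R^n$. Logarithms are natural.

\begin{definition}\label{def:cone}
The \emph{fundamental cone} $\cK(H)$ of a binary matrix $H$ consists of
the nonnegative real vectors $\omega$ such that
$\sum_{i\ne e}h_i\omega_i\ge\omega_e$ for every row $h$ of $H$ and every
$e$ with $h_e=1$. If the rows of $H$ are all the words of $C^\perp$, we
write $\cK(C^\perp)$ and call it the \emph{complete fundamental cone} of
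$C$.
\end{definition}

\begin{definition}\label{def:rep}
A convex set $K\subseteq\R^n$ has a \emph{semidefinite representation of
size $r\geq1$} if it is an affine image of the set of positive
semidefinite matrices in some affine space of real symmetric $r\times r$
matrices. The representation is \emph{linear} if all matrices in this
space are diagonal.
\end{definition}

Thus a linear representation is a linear program with $r$ nonnegative
variables and any number of equations. For a polytope, the least possible
size is the usual linear or semidefinite extension complexity.

\begin{definition}\label{def:sound}
A \emph{relaxation} of $C$ is a convex set $K\supseteq C$. For
$0<\eps\le1$, it is \emph{$\eps$-sound} if
\begin{equation}\label{eq:sound}
\sum_{i\ne e}h_i\omega_i\ \ge\ \eps\,\omega_e
\end{equation}
for all $\omega\in K$, all $h\in C^\perp$ and all $e$ with $h_e=1$.
\end{definition}

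Every convex set between $C$ and $\cK(C^\perp)$ is $1$-sound. Soundness is
a weak demand on the decoder which minimizes the log-likelihood cost over
$K$. Suppose that the zero word is sent and the positions outside the
support of $h$ are erased. Suppose further that bit $e$ arrives in error
with reliability $\eps$, while the other bits of the check arrive
correctly with reliability $1$. Then the zero word is a most likely
codeword. If \eqref{eq:sound} fails, some point of $K$ has smaller cost
than every codeword.

\begin{example}\label{example:hidden}
Let $H$ be a binary matrix with at least $n$ columns, and suppose that $C$
is the projection of its null space to the first $n$ coordinates. The
other coordinates are \emph{hidden bits}. The projection of $\cK(H)$ is a
relaxation of $C$. It has a linear representation whose size is the number
of columns of $H$ plus the number of ones in $H$.

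In the running example of \cite{KLVW}, a code of length $7$ without hidden
bits, the first three checks add up to $(0,0,0,1,0,0,0)$. The
pseudo-codeword $(1,1,1,2,1,1,1)$ found there on a double cover violates
\eqref{eq:sound} for this dual codeword, so one redundant check removes
it. \eexample
\end{example}

\begin{example}\label{example:cycle}
Let $C$ be the cycle code of a graph with $n$ edges. Its dual codewords
are the edge cuts. By the max-flow min-cut theorem, a vector $\omega\ge0$
lies in $\cK(C^\perp)$ exactly when, for each edge $e$, the other edges
with capacities $\omega_i$ can carry a flow of value $\omega_e$ between
the ends of $e$. So $\cK(C^\perp)$ has a linear representation of size
$O(n^2)$, although $C^\perp$ may be exponentially large. Cubic graphs of
logarithmic girth give $k>n/3$ and $d=\Omega(\log n)$. \eexample
\end{example}

We will use representations only through the next lemma. It combines the
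factorization theorem of \cite{Yannakakis,GPT} with a rescaling of the
kind introduced in \cite{BDP}.

\begin{lemma}\label{lemma:factor}
Let $K$ be a relaxation of $C$ with a representation of size $r$. There
are positive semidefinite matrices $M(c)$, $c\in C$, of a common order at
most $r$ and with $\tr M(c)\le r$, which have the following property. For
every affine function $f$ that is nonnegative on $K$, there are
$Y\succeq0$ and $a\ge0$ with
$$
f(c)=\tr(YM(c))+a\quad(c\in C),\qquad \tr Y\le\max_{c\in C}f(c).
$$
If the representation is linear, the $M(c)$ are diagonal.
\end{lemma}

\begin{proof}
Choose a preimage $M(c)$ of each codeword, and restrict all these matrices
to the sum of their ranges. Their convex hull then contains a positive
definite matrix. Let $M_*$ maximize the determinant on this hull, and
replace each $M(c)$ by $M_*^{-1/2}M(c)M_*^{-1/2}$. These steps preserve
diagonal matrices. Now the identity $I$ maximizes the determinant, and
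differentiating in the direction $M(c)-I$ gives $\tr M(c)\le\tr I\le r$.

Let $\mathcal L$ be the affine hull of the $M(c)$. There is an affine map
$\pi$ on $\mathcal L$ which sends $M(c)$ to $c$ and sends every positive
semidefinite element into $K$. Since $I\in\mathcal L$, strong semidefinite
duality gives $Y\succeq0$ and $a\ge0$ with $f(\pi(X))=\tr(YX)+a$ on
$\mathcal L$. Taking $X=I$ gives the bound on $\tr Y$, because
$\pi(I)\in\conv(C)$.
\end{proof}

\section{Thinning}\label{section:thinning}

This section does not involve codes. We show that a certain averaging
operator turns every positive semidefinite function into a near-square of
low degree.

Matrices may be complex and rectangular. We write $\|X\|_s$ for the
Schatten $s$-norm, so that $\|X\|_2$ is the Frobenius norm and
$\|X\|_\infty$ is the operator norm. We use standard facts from
\cite{Bhatia}: H\"older's inequality for these norms, and the operator
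monotonicity and concavity of $X\mapsto X^s$ for $0\le s\le1$. For
$x\in\{0,1\}^N$ and $T\subseteq[N]$, put $\chi_T(x)=\prod_{i\in
T}(-1)^{x_i}$. A function has \emph{degree at most $\ell$} if it is a
combination of the $\chi_T$ with $|T|\le\ell$. For a matrix-valued
function $F$, put $\|F\|_{L^2}=(\E\|F(x)\|_2^2)^{1/2}$, with $x$ uniform.

\begin{definition}\label{def:thinning}
Let $0<\theta\le1$. Given $x\in\{0,1\}^N$, form a random set $D$ by
keeping each element of $\{i : x_i=0\}$ independently with probability
$\theta$. The \emph{thinning} of a function $B$ on the subsets of $[N]$ is
$$
(Z_\theta B)(x)=\E[B(D)\mid x].
$$
\end{definition}

If $x$ is uniform, then $D$ contains each element of $[N]$ independently
with probability $\theta/2$.

\begin{theorem}\label{theorem:thinning}
There is an absolute constant $\eta_0>0$ with the following property. Let
$0<\eta\le\eta_0$, and put
$$
\theta=e^{-1/\eta^3},\qquad \kappa=\theta\,e^{-1/(20\eta)}.
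$$
Let $B$ assign to each $D\subseteq[N]$ a positive semidefinite $r\times r$
matrix of trace at most $1$. Then there is a matrix-valued function $S$ of
degree at most $100\kappa N$ such that
$$
\|Z_\theta B-S^*S\|_{L^2}\le1000\,e^{-\kappa N}.
$$
\end{theorem}

The error does not depend on $r$. For our application it is essential that
$\kappa$ is much smaller than $\theta/\log(1/\theta)$. In the rest of the
section, $\eta\le1/100$ is sufficiently small and
$$
p=1+\eta,\qquad p'=p/\eta,\qquad \lambda=1.8\,\theta^{-1/p'}.
$$
Thus $p$ and $p'$ are conjugate exponents. We need three lemmas. For
$P,Q\succeq0$, let
$$
\Br(Q,P)=\tr Q^p-\tr P^p-p\tr\big(P^\eta(Q-P)\big)
$$
be the Bregman divergence of $\tr X^p$. Its joint convexity is known
\cite{PV}; we recall a proof along the way.

\begin{lemma}\label{lemma:trace}
Let $X,Y,P,Q\succeq0$, and let $L>0$ satisfy $L^\eta\ge p$. Then
\begin{enumerate}
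\item[(a)] $\tr(X+Y)^p\le\tr X^p+p\tr(X^\eta Y)+\tr Y^p$;
\item[(b)] $\Br(Q,P)\ge(1-pL^{-\eta})\tr(Q-LP)_+^p$, where the subscript
denotes the positive part.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity, assume that the four matrices are positive definite. For
Hermitian $W$, let $\mathcal H_X(W)$ be the second derivative of
$\tr(X+sW)^p$ at $s=0$. In an eigenbasis of $X$, with eigenvalues $x_a$,
$$
\mathcal H_X(W)=p\sum_{a,b}\frac{x_a^\eta-x_b^\eta}{x_a-x_b}|W_{ab}|^2
=p\eta\int_0^1\big\langle W,(\mathcal T_u^{1-\eta})^{-1}W\big\rangle\,du,
$$
where $\mathcal T_u$ is the positive operator $W\mapsto uXW+(1-u)WX$. The
operator $\mathcal T_u^{1-\eta}$ is increasing and concave in $X$. Also
$\langle W,\mathcal A^{-1}W\rangle=\sup_V(2\operatorname{Re}\langle
V,W\rangle-\langle V,\mathcal AV\rangle)$ for positive $\mathcal A$. Hence
$\mathcal H_X(W)$ is decreasing in $X$ and jointly convex in $(X,W)$.
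Taylor's formula gives
$$
\Br(Q,P)=\int_0^1(1-s)\,\mathcal H_{P+s(Q-P)}(Q-P)\,ds,
$$
so $\Br$ is jointly convex. Moreover,
$\Br(X+Y,X)\le\int_0^1(1-s)\mathcal H_{sY}(Y)\,ds=\tr Y^p$, which is (a).

For (b), work in an eigenbasis of $Q-LP$ and average over conjugations by
diagonal sign matrices. Joint convexity gives
$\Br(Q,P)\ge\sum_a\Br(Q_{aa},P_{aa})$. Every term is nonnegative. For
scalars $v>Lu\ge0$ we have
$$
\Br(v,u)=v^p+\eta u^p-pu^\eta v\ge(1-pL^{-\eta})v^p
\ge(1-pL^{-\eta})(v-Lu)^p .
$$
Summing over the indices with $Q_{aa}>LP_{aa}$ proves (b).
\end{proof}

The next lemma treats one coordinate. It finds a square root of the
thinned function whose nonconstant coefficient can be given the large
weight $\lambda$ at almost no cost.

\begin{lemma}\label{lemma:step}
For $r\times r$ matrices $P,Q\succeq0$, there are $2r\times r$ matrices
$R_0,R_1$ with
$$
(R_0+R_1)^*(R_0+R_1)=(1-\theta)P+\theta Q,\qquad
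(R_0-R_1)^*(R_0-R_1)=P,
$$
and
$$
\tr(R_0R_0^*+\lambda R_1R_1^*)^p\le(1+\kappa)\max\{\tr P^p,\tr Q^p\}.
$$
\end{lemma}

\begin{proof}
Scale so that the maximum is $1$. Asymptotic notation refers to
$\eta\to0$, with absolute constants. Put $L=\eta^{-1/\eta}$, so that
$L^\eta=1/\eta$, and put $A=(Q-LP)_+$. Then $\tr A^p\le\tr Q^p\le1$.

Since $Q\preceq LP+A$, there is a contraction $[\Gamma_1,\Gamma_2]$ with
$\sqrt Q=\Gamma_1\sqrt{LP}+\Gamma_2\sqrt A$. Write this as
$$
\sqrt Q=Y\sqrt P+\Xi,\qquad \|Y\|_\infty\le\sqrt L,\qquad
\|\Xi\|_{2p}^{2p}\le\tr A^p .
$$
Define
$$
W=\begin{pmatrix}\sqrt{1-\theta}\,I\\ \sqrt\theta\,Y\end{pmatrix},\quad
U=W(W^*W)^{-1/2},\quad
S_0=\begin{pmatrix}\sqrt{1-\theta}\sqrt P\\ \sqrt\theta\sqrt Q\end{pmatrix},
\quad S_1=U\sqrt P .
$$
The spectrum of $W^*W$ lies in $[1-\theta,1+\theta L]$. So $U$ is an
isometry with $\|W-U\|_\infty\le\theta L$, and its lower block $U_2$ has
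operator norm at most $2\sqrt{\theta L}$. Take $R_0=(S_0+S_1)/2$ and
$R_1=(S_0-S_1)/2$. The two required identities hold. Furthermore,
$$
\Delta:=S_0-S_1=\Delta'+\Delta'',\qquad \Delta'=(W-U)\sqrt P,\qquad
\Delta''=\begin{pmatrix}0\\ \sqrt\theta\,\Xi\end{pmatrix},
$$
and $\|\Delta'\|_{2p}\le\theta L$. Let
$X=(S_0S_0^*+S_1S_1^*)/2=R_0R_0^*+R_1R_1^*$; note that $\|X\|_p\le1$. By
Lemma~\ref{lemma:trace}(a), the trace to be estimated is at most
\begin{equation}\label{eq:three}
\tr X^p+\frac{p\lambda}4\tr(\Delta^*X^\eta\Delta)
+\Big(\frac\lambda4\Big)^p\|\Delta\|_{2p}^{2p}.
\end{equation}
We bound the three terms in turn.

For the first, use convexity, Lemma~\ref{lemma:trace}(a) and
$(1-\theta)^p\le1-p\theta+\theta^p$ to get
\begin{align*}
\tr X^p&\le\tfrac12\tr P^p+\tfrac12\tr\big((1-\theta)P+\theta Q\big)^p\\
&\le\tr P^p+\tfrac{\theta}2\,p\tr\big(P^\eta(Q-P)\big)+\theta^p\\
&=\big(1-\tfrac\theta2\big)\tr P^p+\tfrac\theta2\tr Q^p
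-\tfrac\theta2\Br(Q,P)+\theta^p .
\end{align*}
Since $\theta^p=\theta e^{-1/\eta^2}=o(\kappa)$,
Lemma~\ref{lemma:trace}(b) yields
\begin{equation}\label{eq:first}
\tr X^p\le1-\tfrac12(1-p\eta)\,\theta\tr A^p+o(\kappa).
\end{equation}

For the second, H\"older's inequality gives
$\tr(\Delta'^*X^\eta\Delta')\le\theta^2L^2$. The lower right block of $X$
is $X_{22}=(\theta Q+U_2PU_2^*)/2$, so $\|X_{22}\|_p\le3\theta L$. Operator
concavity gives $(X^\eta)_{22}\preceq(X_{22})^\eta$, and therefore
$\tr(\Delta''^*X^\eta\Delta'')\le\theta(3\theta L)^\eta$. Since
$\lambda\theta^\eta=1.8\,e^{-1/(p\eta)}$, the second term of
\eqref{eq:three} is at most
$$
\frac{p\lambda}2\big(\theta^2L^2+\theta(3\theta L)^\eta\big)
=O\big(\theta^{3/2}+\theta\eta^{-1}e^{-1/(2\eta)}\big)=o(\kappa).
$$

For the third, we have
$\|\Delta\|_{2p}\le\sqrt\theta\,(\|\Xi\|_{2p}+\sqrt\theta L)$ and
$(\lambda\theta/4)^p=0.45^p\,\theta$. So this term is at most
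$$
0.45\,\theta\tr A^p+O(\theta^{3/2}L)=0.45\,\theta\tr A^p+o(\kappa).
$$
The negative term of \eqref{eq:first} absorbs $0.45\,\theta\tr A^p$. Hence
\eqref{eq:three} is at most $1+o(\kappa)$.
\end{proof}

The last lemma passes from coefficients back to values. It uses the
inequality of Ball, Carlen and Lieb \cite{BCL}: for $s\ge2$,
\begin{equation}\label{eq:BCL}
\tfrac12\big(\|V+W\|_s^2+\|V-W\|_s^2\big)\le\|V\|_s^2+(s-1)\|W\|_s^2 .
\end{equation}
The constant $1.5$ below matters, because it must be smaller than the
constant $1.8$ in $\lambda$.

\begin{lemma}\label{lemma:evaluate}
Let $R_0,R_1$ be matrices of the same shape, let $0\le\sigma\le1/100$, and
let $\chi$ be a uniform random sign. Then
$$
\big(\E\|R_0+\sigma\chi R_1\|_{2p}^4\big)^{1/2}
\le\big(1+(1.5\,\sigma^2)^{p'}\big)\,\big\|[R_0,R_1]\big\|_{2p}^2 .
$$
\end{lemma}

\begin{proof}
Put $X=R_0R_0^*$ and $Y=R_1R_1^*$, and scale so that $\tr(X+Y)^p=1$. Let
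$\alpha=\|X\|_p$ and $u=1-\alpha^p$. Since $(X+Y)^\eta$ dominates both
$X^\eta$ and $Y^\eta$, we have
$$
\tr Y^p\le u,\qquad \tr(X^\eta Y)\le u .
$$
The function $\varphi(s)=\|R_0+sR_1\|_{2p}^2$ is convex, with
$\varphi(0)=\alpha\le1-0.99u$. If $R_0=0$, then $\varphi'(0)=0$.
Otherwise, the Cauchy--Schwarz inequality gives
$$
|\varphi'(0)|=2\alpha^{-\eta}\,|\operatorname{Re}\tr(R_0^*X^\eta R_1)|
\le2\alpha^{p/2-\eta}\sqrt u\le2\sqrt u .
$$
Write $\varphi(\pm\sigma)=\alpha\pm\sigma\varphi'(0)+e_\pm$. Convexity
gives $e_\pm\ge0$, and \eqref{eq:BCL} gives
$(e_++e_-)/2\le1.02\,\sigma^2u^{1/p}$. By the triangle inequality,
$$
\big(\E\,\varphi(\sigma\chi)^2\big)^{1/2}
\le\sqrt{(1-0.99u)^2+4\sigma^2u}+1.02\sqrt2\,\sigma^2u^{1/p}.
$$
For $0\le u\le1$ we have
$(1-0.97u)^2-(1-0.99u)^2\ge0.0008u\ge4\sigma^2u$. So the right side is at
most $1+0.97\,(1.5\,\sigma^2u^{1/p}-u)$. Young's inequality
$1.5\,\sigma^2u^{1/p}\le u+(1.5\,\sigma^2)^{p'}$ completes the proof.
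\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:thinning}]
We first show that, for any positive semidefinite function $B$, there is a
block row $\cR=[R_T]_{T\subseteq[N]}$ with
\begin{equation}\label{eq:gram}
Z_\theta B=R^*R,\qquad R=\sum_T\lambda^{-|T|/2}\chi_TR_T,\qquad
\|\cR\|_{2p}^{2p}\le(1+\kappa)^N\max_D\tr B(D)^p .
\end{equation}
We use induction on $N$, for all $r$ at once. For $N=0$, take
$R=\sqrt{B(\emptyset)}$. For $N\ge1$ and each $D\subseteq[N-1]$, apply
Lemma~\ref{lemma:step} to $P=B(D)$ and $Q=B(D\cup\{N\})$, and set
$$
B'(D)=[R_0,\sqrt\lambda R_1]^*[R_0,\sqrt\lambda R_1],\qquad
V(x_N)=\begin{pmatrix}I\\ \lambda^{-1/2}(-1)^{x_N}I\end{pmatrix}.
$$
Then $\max\tr B'^p\le(1+\kappa)\max\tr B^p$ and
$$
(Z_\theta B)(x)=V(x_N)^*\,(Z_\theta B')(x_1,\dots,x_{N-1})\,V(x_N).
$$
Apply the inductive hypothesis to $B'$, and split each of the resulting
blocks as $[R_T,R_{T\cup\{N\}}]$. This proves \eqref{eq:gram}.

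Now let $\tr B\le1$, so that $\|\cR\|_{2p}^2\le e^{\kappa N}$. Put
$z=\sqrt{1.1}$ and $\sigma=z/\sqrt\lambda$. Then $\sigma\le1/100$ and
$$
(1.5\,\sigma^2)^{p'}=(11/12)^{p'}\theta\le\kappa .
$$
For complex $\zeta$ with $|\zeta|=z$, let
$R_\zeta=\sum_T(\zeta/\sqrt\lambda)^{|T|}\chi_TR_T$. Write
$[\![G]\!]=(\E\|G(x)\|_{2p}^4)^{1/4}$. Apply Lemma~\ref{lemma:evaluate}
once for each coordinate, each time splitting the current block row into
two halves and absorbing the phase of $\zeta$ into the second half. We
obtain
$$
[\![R_\zeta]\!]^2\le(1+\kappa)^N\|\cR\|_{2p}^2\le e^{2\kappa N}.
$$
The part $R^{(j)}$ of $R$ of degree exactly $j$ is the average of
$\zeta^{-j}R_\zeta$ over the circle $|\zeta|=z$. Hence
$[\![R^{(j)}]\!]\le z^{-j}e^{\kappa N}$.

Let $S=\sum_{j\le100\kappa N}R^{(j)}$. Since $\sum_{j\ge0}z^{-j}<22$, both
$[\![R]\!]$ and $[\![S]\!]$ are at most $22e^{\kappa N}$, while
$[\![R-S]\!]\le22z^{-100\kappa N}e^{\kappa N}$. As $2p\le4$, H\"older's
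inequality gives
$$
\|R^*R-S^*S\|_{L^2}\le[\![R-S]\!]\,\big([\![R]\!]+[\![S]\!]\big)
\le968\,z^{-100\kappa N}e^{2\kappa N}.
$$
Finally, $100\log z>3$.
\end{proof}

\section{The Complete Fundamental Cone}\label{section:cone}

We now show that a sound relaxation produces a function whose thinning is
\emph{far} from every positive semidefinite function of low degree. The
first step is to puncture $C$ to a very high rate.

\begin{lemma}\label{lemma:puncture}
Let $0<\theta\le1$, and let $t$ be an integer with $3\le t\le n$ and
\begin{equation}\label{eq:condition}
t\log\frac{en}t\le\frac{\theta kd}{256\,n}.
\end{equation}
Then there is a set $J$ of at most $k+\theta k/4$ coordinates on which
every nonzero codeword has weight greater than $t$.
\end{lemma}

\begin{proof}
Let $J$ consist of an information set together with each other coordinate,
independently, with probability $\theta k/(8n)$. By Markov's inequality,
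$|J|\le k+\theta k/4$ with probability at least $1/2$.

Put $\mu=\theta kd/(16n)$. By \eqref{eq:condition}, we have
$t\le\mu/16\le d/2$. At most $(en/t)^t\le e^{\mu/16}$ nonzero codewords
have weight at most $t$ on the information set. Each of them has at least
$d/2$ ones elsewhere, so its expected weight on the random part of $J$ is
at least $\mu$. By Chernoff's bound, that weight is at most $t$ with
probability at most $e^{-\mu/8}$. The probability that this happens for
some such codeword is at most $e^{-\mu/16}\le e^{-3}<1/2$.
\end{proof}

\begin{theorem}\label{theorem:far}
Let $\ell\ge1$ be an integer such that $t=3\ell$ and $\theta$ satisfy the
hypotheses of Lemma~\ref{lemma:puncture}. Let $K$ be an $\eps$-sound
relaxation of $C$ with a representation of size $r$. Then there are an
integer $N$ with $k-1\le N\le n$ and a function $B$ on the subsets of
$[N]$ such that:
\begin{enumerate}
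\item the values of $B$ are positive semidefinite matrices of order and
trace at most $r$, and they are diagonal if the representation is linear;
\item every function $\Sigma$ of degree at most $\ell$ with positive
semidefinite values satisfies
$$
\|Z_\theta B-\Sigma\|_{L^2}\ge\frac{\eps}{2n^2}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $J$ from Lemma~\ref{lemma:puncture}, and let $C_J$ be the projection
of $C$ to $J$. This code has dimension $k$, redundancy at most
$\theta k/4$ and minimum distance greater than $t$.

\emph{The codewords.} Choose each element of $J$ independently with
probability $\theta/2$. By Chernoff's bound, the chosen set has more than
$\theta k/4$ elements with probability at least
$1-e^{-\theta k/16}\ge1/2$; here \eqref{eq:condition} gives
$\theta k\ge768$. In that event it contains the support of a nonzero word
of $C_J$. So there is a coordinate $e\in J$ such that, with probability at
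least $1/(2n)$, the chosen set contains the support of a word of $C_J$
which is $1$ at $e$.

Identify $J\setminus\{e\}$ with $[N]$. For $D\subseteq[N]$, let
$c^D\in C$ be a codeword with $c^D_e=1$ which vanishes on
$[N]\setminus D$, if there is one, and let $c^D=0$ otherwise. Define
$B(D)=M(c^D)$, with $M$ as in Lemma~\ref{lemma:factor}. This gives (1).
For $i\in J$, let $f_i$ be the thinning of the function
$D\mapsto c^D_i$. Then
\begin{equation}\label{eq:planted}
\E f_e\ge\frac1{2n},\qquad x_if_i(x)=0\quad(i\in[N]).
\end{equation}
The second relation holds because $x_i=1$ forces $i\notin D$.

\emph{The checks.} Since $C_J$ has minimum distance greater than $t$, any
$t$ coordinates of a uniform word of $C_J^\perp$ are independent and
uniform. Let $h$ be uniform among the words of $C_J^\perp$ with $h_e=1$.
Extended by zeros, $h$ is a word of $C^\perp$. Viewed as a point of
$\{0,1\}^N$, it has any $2\ell$ coordinates independent and uniform. Thus
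a function of degree at most $2\ell$ has the same mean at $h$ as at a
uniform point.

By soundness and Lemma~\ref{lemma:factor}, for each value of $h$ there are
$Y_h\succeq0$ and $a_h\ge0$ with $\tr Y_h\le n$ and
$$
\tr(Y_hB(D))=\sum_{i\in[N]}h_ic^D_i-\eps c^D_e-a_h
\qquad(D\subseteq[N]).
$$
Let $F=Z_\theta B$, and let a bar denote orthogonal projection onto the
functions of degree at most $\ell$. For fixed $h$, apply $Z_\theta$ and
then this projection to the last identity. The result is
$$
\tr\big(Y_h\bar F(x)\big)=\sum_{i\in[N]}h_i\bar f_i(x)-\eps\bar f_e(x)-a_h
\qquad(x\in\{0,1\}^N).
$$

\emph{The comparison.} Now put $x=h$ and average over $h$. The function
$x_i\bar f_i(x)$ has degree at most $2\ell$, and $x_i$ has degree
$1\le\ell$. So \eqref{eq:planted} gives
$$
\E_h\big[h_i\bar f_i(h)\big]=\E_x\big[x_i\bar f_i(x)\big]
=\E_x\big[x_if_i(x)\big]=0 .
$$
Likewise $\E_h\bar f_e(h)=\E f_e$. Hence
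$$
\E_h\tr\big(Y_h\bar F(h)\big)\le-\frac\eps{2n}.
$$
On the other hand, $\tr(Y_h\Sigma(h))\ge0$ and $\|Y_h\|_2\le n$. Since
$\|\bar F(x)-\Sigma(x)\|_2^2$ has degree at most $2\ell$, we get
$$
\E_h\tr\big(Y_h\bar F(h)\big)\ge-n\,\E_h\|\bar F(h)-\Sigma(h)\|_2
\ge-n\|\bar F-\Sigma\|_{L^2}\ge-n\|F-\Sigma\|_{L^2}.
$$
The two estimates together prove (2).
\end{proof}

\section{Good Codes}\label{section:good}

Theorems~\ref{theorem:thinning} and \ref{theorem:far} combine to give our
main result.

\begin{theorem}\label{theorem:good}
There is an absolute constant $a$ with the following property. Let $C$ be
a binary linear $[n,k,d]$ code, and put
$$
\gamma=\exp\Big(-a\log^3\frac{2n^2}{kd}\Big).
$$
Then every semidefinite representation of an $\eps$-sound relaxation of
$C$ has size
$$
r\ge\frac{\eps\,e^{\gamma k}}{4000\,n^2}.
$$
\end{theorem}

\begin{proof}
Let $\eta=c_0/\log(2n^2/(kd))$, where $c_0$ is a small absolute constant,
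and take $\theta$ and $\kappa$ as in Theorem~\ref{theorem:thinning}. If
$c_0$ is small enough, then $\eta\le\eta_0$ and
$$
1200\,\eta^{-3}e^{-1/(40\eta)}\le\frac1{256},\qquad
e^{-1/(40\eta)}\le\frac{kd}{n^2}.
$$
Also $\log(1/\kappa)\le2\eta^{-3}$, so $\kappa\ge\gamma$ for
$a=2c_0^{-3}$. We may assume that $\kappa k\ge1$, since otherwise the
asserted bound is less than $1$.

Let $\ell=\lfloor200\kappa n\rfloor$ and $t=3\ell$. Then
$3\le t\le600\kappa n\le n$, and
$$
t\log\frac{en}t\le600\kappa n\log\frac1\kappa
\le1200\,\eta^{-3}e^{-1/(20\eta)}\theta n\le\frac{\theta kd}{256\,n}.
$$
So Theorem~\ref{theorem:far} supplies $N$ and $B$. Apply
Theorem~\ref{theorem:thinning} to $B/r$, and let $\Sigma=rS^*S$. This
function is positive semidefinite and has degree at most $\ell$. Therefore
$$
\frac\eps{2n^2}\le1000\,r\,e^{-\kappa N}\le2000\,r\,e^{-\kappa k}.\qedhere
$$
\end{proof}

\begin{corollary}\label{cor:good}
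For all $R,\delta>0$ there is $c>0$ such that the following holds for all
large $n$. If $k\ge Rn$ and $d\ge\delta n$, then no $2^{-cn}$-sound
relaxation of $C$ has a semidefinite representation of size at most
$2^{cn}$. In particular, the smallest linear and semidefinite
representations of $\conv(C)$, of the cone generated by $C$, and of
$\cK(C^\perp)$ all have size $2^{\Theta(n)}$.
\end{corollary}

\begin{proof}
The number $\gamma$ is bounded below in terms of $R\delta$, which gives
the first assertion. The three sets are $1$-sound. The first two have
linear representations of size $2^k$, and the third is defined by at most
$n+n2^{n-k}$ inequalities.
\end{proof}

In the original language of graph covers, the conclusion reads as follows.

\begin{corollary}\label{cor:covers}
Let $C$ and $c$ be as in Corollary~\ref{cor:good}. Let $H$ be any
parity-check matrix for $C$, possibly with redundant rows and hidden bits,
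which has at most $2^{cn-1}$ entries. Then some finite cover of the Tanner
graph of $H$ carries a codeword whose unscaled pseudo-codeword
$(p_1,p_2,\dots)$ satisfies
$$
p_e>2^{cn}\sum_{i\ne e}h_ip_i
$$
for some $h\in C^\perp$ and some $e$ with $h_e=1$.
\end{corollary}

\begin{proof}
By Example~\ref{example:hidden} and Corollary~\ref{cor:good}, some point
of $\cK(H)$ satisfies such an inequality. The inequality is strict and
homogeneous, and the rays through the unscaled pseudo-codewords are dense
in $\cK(H)$ \cite[Theorem~4.6]{KLVW}.
\end{proof}

\begin{example}
Theorem~\ref{theorem:good} does not require the relative distance to be
constant. A narrow-sense primitive BCH code of designed distance about
$n/\log_2n$ has $kd/n^2=\Omega(1/\log n)$. So every semidefinite
representation of its codeword polytope has size at least
$\exp(n^{1-o(1)})$. \eexample
\end{example}

\section{The General Case}\label{section:general}

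For codes of much smaller distance, Theorem~\ref{theorem:good} says
nothing, because the degree in Theorem~\ref{theorem:thinning} is
proportional to $N$. For scalar functions we can remove the dependence on
$N$ altogether. This leads to a bound for linear representations of all
codes.

\begin{theorem}\label{theorem:general}
Let $C$ be a binary linear $[n,k,d]$ code, and put
$\Lambda=kd/(n\log(en))$. Then every linear representation of an
$\eps$-sound relaxation of $C$ has size
$$
r\ge\frac{\eps}{20\,n^2}\exp\Big(\frac{\Lambda^{1/3}}{2500}\Big).
$$
In particular, if a $1$-sound relaxation has a linear representation of
polynomial size, then $kd=O(n\log^4n)$.
\end{theorem}

In this section $q\ge4$ is an even integer, $\theta=10^{-5}q^{-2}$, and
$\lambda$ now denotes $1/(20q\theta)=5000q$. We let $x$ be uniform and let
$D$ be as in Definition~\ref{def:thinning}. Put
$$
\psi_i(D)=\frac{\one[i\in D]-\theta/2}{1-\theta/2},\qquad
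\psi_U=\prod_{i\in U}\psi_i .
$$
The $\psi_i$ are independent, with $\E\psi_i=0$, $|\psi_i|\le1$ and
$\E\psi_i^2\le\theta$. Moreover $\E[\chi_U(x)\mid D]=\psi_U(D)$, so the
coefficient of $\chi_U$ in $Z_\theta g$ is $\E[g\psi_U]$. We use Bonami's
inequality \cite[Chapter~9]{ODonnell}: for $s\ge2$,
$$
\Big\|\sum_Ub_U\chi_U\Big\|_{L^s}^2\le\sum_U(s-1)^{|U|}b_U^2 .
$$

The next two lemmas are forms of hypercontractivity for global functions.
The replacement argument is due to Keevash, Lifshitz, Long and Minzer
\cite{KLLM}, and Lemma~\ref{lemma:spread} is closely related to the level
inequalities of \cite{KLM}. We give short proofs of the versions we need.

\begin{lemma}\label{lemma:moment}
For all real numbers $b_U$,
$$
\E\Big(\sum_Ub_U\psi_U\Big)^q\le\sum_V\big(\theta(2q)^q\big)^{|V|}
\Big(\sum_{U\supseteq V}(3q\theta)^{|U\setminus V|}b_U^2\Big)^{q/2}.
$$
\end{lemma}

\begin{proof}
For real $a$ and $b$,
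$$
\E(a+b\psi_i)^q\le a^q+\theta\sum_{j\ge2}\binom qj|a|^{q-j}|b|^j .
$$
If $|b|\le|a|/q$, the sum is at most
$\binom q2b^2(|a|+|b|)^{q-2}\le3\binom q2a^{q-2}b^2$. Otherwise it is at
most $(2qb)^q$. In either case, with $\chi$ an independent uniform sign,
$$
\E(a+b\psi_i)^q\le\E\big(a+\sqrt{3\theta}\,b\chi\big)^q+\theta(2q)^qb^q .
$$
Apply this to each coordinate in turn, conditioning on the others. Let $V$
record the coordinates at which the second term is taken. The left side of
the lemma is then at most
$$
\sum_V\big(\theta(2q)^q\big)^{|V|}\,
\E\Big(\sum_{U\supseteq V}(3\theta)^{|U\setminus V|/2}b_U
\chi_{U\setminus V}\Big)^q,
$$
and Bonami's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lemma:spread}
Suppose that $0\le g\le e^q$ and that
$\E[g\mid V\subseteq D]\le2^{|V|}$ for every set $V$. Then
$$
\sum_U\lambda^{|U|}\big(\E[g\psi_U]\big)^2\le e^2 .
$$
\end{lemma}

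\begin{proof}
Put
$w(V)=\sum_{U\cap V=\emptyset}\lambda^{|U|}
(\E[g\psi_U\mid V\subseteq D])^2$.
Let $m$ be the maximum of $4^{-|V|}w(V)$, attained at $V_0$. It suffices
to show that $m\le e^2$. The function $2^{-|V_0|}g(V_0\cup\,\cdot\,)$ on
the remaining coordinates satisfies the same hypotheses. So we may assume
that $w(\emptyset)=m$ and that $w(V)\le4^{|V|}m$ for all $V$.

Write $a_U=\E[g\psi_U]$ and
$$
m_V=\sum_{U\supseteq V}2^{-|U\setminus V|}\lambda^{|U|}a_U^2,
\qquad\text{so that}\qquad \sum_V2^{-|V|}m_V=m .
$$
Expanding $\psi_V$ shows that, for $U$ disjoint from $V$,
$$
a_{U\cup V}=\Big(\frac\theta{2-\theta}\Big)^{|V|}\sum_{V'\subseteq V}
(-1)^{|V\setminus V'|}\,\E[g\psi_U\mid V'\subseteq D].
$$
The triangle inequality in weighted $\ell^2$ therefore gives
$$
m_V\le(\lambda\theta^2)^{|V|}
\Big(\sum_{V'\subseteq V}\sqrt{w(V')}\Big)^2\le(9\lambda\theta^2)^{|V|}m .
$$

Let $P=\sum_U\lambda^{|U|}a_U\psi_U$. Since $3q\theta\lambda\le1/2$,
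Lemma~\ref{lemma:moment} gives
$$
\E P^q\le\sum_V\big(\theta(2q)^q\lambda^{q/2}\big)^{|V|}m_V^{q/2}
\le m^{q/2-1}\sum_V\beta^{|V|}m_V,
$$
where
$$
\beta=\theta(2q)^q\lambda^{q/2}(9\lambda\theta^2)^{q/2-1}
=\frac{20q}9\,(0.3)^q\le\frac12 .
$$
Thus $\|P\|_{L^q}\le\sqrt m$. From $\E g\le1$ and $g\le e^q$ we get
$\|g\|_{L^{q/(q-1)}}\le e$. H\"older's inequality now yields
$m=\E[gP]\le e\sqrt m$.
\end{proof}

We can now prove the scalar counterpart of
Theorem~\ref{theorem:thinning}. The decomposition in its proof is the
usual one into pieces that are spread outside a small core; compare
\cite{GLMWZ,KMR}.

\begin{proposition}\label{prop:scalar}
For every $N$ and every function $B$ from the subsets of $[N]$ to $[0,1]$,
there is a nonnegative function $\Sigma$ of degree at most $5q$ with
$\|Z_\theta B-\Sigma\|_{L^2}\le2e^{-q/2}$.
\end{proposition}

\begin{proof}
First let $g$ satisfy the hypotheses of Lemma~\ref{lemma:spread}, with
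$\E g=1$. Write $Z_\theta g=1+\sum_{j\ge1}u_j$, where $u_j$ is the part of
degree exactly $j$. Then $\sum_j\lambda^j\|u_j\|_{L^2}^2\le e^2$. For
$1\le j\le q$, let $q_j$ be the least even integer with $q_j\ge q/j$, and
set
$$
\Sigma_g=1+\sum_{j=1}^q\big(u_j+2^{-j}(2^ju_j)^{q_j}\big).
$$
This function has degree at most $3q$. It is nonnegative, because
$1+v+v^{q_j}\ge0$ for all real $v$ and $\sum_j2^{-j}\le1$. Since
$q_j\le q$, Bonami's inequality gives
$$
\|2^ju_j\|_{L^{2q_j}}\le e\,(8q/\lambda)^{j/2}=e\,(0.04)^j\le e^{-2j}.
$$
So $\|(2^ju_j)^{q_j}\|_{L^2}\le e^{-2q}$. The omitted part
$\sum_{j>q}u_j$ has norm at most $e\lambda^{-q/2}\le e^{-2q}$. Hence
\begin{equation}\label{eq:piece}
\|Z_\theta g-\Sigma_g\|_{L^2}\le e^{-q}.
\end{equation}

Now we decompose $B$. Start with $B'=B$, and repeat the following step
while $\E B'\ge e^{-q}$. Choose $T$ to maximize
$2^{-|T|}\E[B'\mid T\subseteq D]$, and put $b=\E[B'\mid T\subseteq D]$.
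Then $2^{|T|}e^{-q}\le b\le1$, so $2^{|T|}\le e^q$ and $|T|\le2q$. By the
choice of $T$, the function $g=B'(T\cup\,\cdot\,)/b$ on the remaining
coordinates has mean $1$ and satisfies the hypotheses of
Lemma~\ref{lemma:spread}. The piece $B'\one[T\subseteq D]$ has mean
$\mu=(\theta/2)^{|T|}b$, and its thinning is
$$
\mu\,2^{|T|}\,\one[x_i=0\text{ for all }i\in T]\cdot Z_\theta g .
$$
Replace $Z_\theta g$ here by $\Sigma_g$. The result is nonnegative and has
degree at most $5q$, and by \eqref{eq:piece} the error is at most
$\mu2^{|T|/2}e^{-q}\le\mu e^{-q/2}$. Subtract the piece from $B'$.

The support of $B'$ shrinks at each step, so the process stops. The means
$\mu$ add up to at most $1$, and the final remainder satisfies
$\|Z_\theta B'\|_{L^2}^2\le\E B'<e^{-q}$. Let $\Sigma$ be the sum of the
approximations to the pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
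Let $q$ be the largest even integer with $q\le\Lambda^{1/3}/737$. If
$q<4$, the asserted bound is less than $1$. Otherwise let $\ell=5q$. Since
$737^3>15\cdot256\cdot10^5$, we have
$$
3\ell\log(en)\le\frac{\theta kd}{256\,n}.
$$
So Theorem~\ref{theorem:far} supplies a diagonal function $B$. Apply
Proposition~\ref{prop:scalar} to each of the at most $r$ diagonal entries
of $B/r$. This gives
$$
\frac\eps{2n^2}\le2r^{3/2}e^{-q/2},\qquad\text{and hence}\qquad
r\ge\frac{\eps\,e^{q/3}}{4n^2}.
$$
The bound follows from $q\ge\Lambda^{1/3}/737-2$.
\end{proof}

\begin{example}
A Reed--Muller code whose rate stays away from $0$ and $1$ has
$d=n^{1/2-o(1)}$. Every linear representation of its codeword polytope, or
of its complete fundamental cone, therefore has size at least
$\exp(n^{1/6-o(1)})$. In the other direction, the cycle codes of
Example~\ref{example:cycle} show that $O(n\log^4n)$ in
Theorem~\ref{theorem:general} cannot be replaced by $o(n\log n)$.
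\eexample
\end{example}

\begin{remark}
A direct sum of good codes of length $b$ has $kd/n=\Theta(b)$, and its
codeword polytope has a linear representation of size at most $n2^b$. So
the exponent $1/3$ in Theorem~\ref{theorem:general} cannot be raised above
$1$. We do not know whether $1$ is the true exponent, as it is for
trellises \cite{LV}. Nor do we know whether semidefinite representations
must be large when $d$ is only a small power of $n$. By
Theorem~\ref{theorem:far}, this would follow from a matrix version of
Proposition~\ref{prop:scalar}.
\end{remark}

\end{document}
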